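\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={152mm,225mm},centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\ex}{\mathrm e}\newcommand{\dd}{\,\mathrm d}
\newcommand{\al}{\alpha}\newcommand{\om}{\omega}\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}\newcommand{\sig}{\sigma}\newcommand{\eps}{\epsilon}
\newcommand{\cH}{\mathcal H}\newcommand{\cN}{\mathcal N}\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}\newcommand{\cB}{\mathcal B}\newcommand{\sx}{\mathsf x}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1)}\ }

\begin{document}

\begin{center}
{\LARGE Analytic tori with definite twist need not be sticky}

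\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We give a closed formula for a real analytic Hamiltonian in three degrees of freedom with an invariant torus of arbitrary frequency and positive definite twist. The formula contains two phases. For almost all their values the torus is Lyapunov unstable, and we bound the escape time in terms of the rational approximations of the frequency. For exponentially Liouville frequencies the bound is a simple exponential, which answers a question of Fayad and Sauzin. In four degrees of freedom the formula yields a Hamiltonian that is polynomial in the actions and trigonometric polynomial in the angles, with an unstable Diophantine torus of positive definite twist.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $H(\theta,I)=\om\cdot I+O(|I|^2)$ be a real analytic Hamiltonian on $\T^N\times\R^N$, where $\T=\R/\Z$. The torus $\cT_0=\{I=0\}$ is invariant, and its \emph{twist} is the average of $\partial_I^2H(\theta,0)$. Suppose that the twist is positive definite and that $\om$ is Diophantine with exponent $\tau$. Then an orbit that starts $\rho$-close to $\cT_0$ remains $2\rho$-close for a time
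\begin{equation}\label{sticky}
\exp\exp\big(c\rho^{-1/(\tau+1)}\big).
\end{equation}
This is due to Morbidelli and Giorgilli \cite{MG}; see \cite[Theorem A]{BFN} for the form just stated. One says that the torus is \emph{sticky}.

Fayad and Sauzin \cite{FS} showed by Gevrey examples that the escape time can indeed be doubly exponential. Their perturbations are compactly supported, so they are not analytic, and their estimates do not see the arithmetic of $\om$. They proposed to look for a single analytic perturbation acting on all the nearby resonances. They also asked \cite[Question 1]{FS} whether a non-resonant torus with positive definite twist, analytic or Gevrey, can be only exponentially stable.

Unstable analytic tori without definite twist were constructed in \cite{F,FF}. Recently Fayad, Paradela, Saprykina and Seara \cite[Theorem C]{FPSS} proved that, for $N\ge5$, the integrable Hamiltonians in an open dense set have analytic perturbations for which $\cT_0$ is unstable. This includes convex Hamiltonians. Their perturbations come from genericity arguments, and their theorem does not estimate the escape time.

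Informally, we prove the following.

\medskip
\noindent\textbf{Theorem.} \emph{For every $N\ge3$ and every $\om\ne0$ there is a Hamiltonian, polynomial in the actions and rational in the sines and cosines of the angles, for which $\cT_0$ has positive definite twist and is Lyapunov unstable. For suitable non-resonant $\om$ the torus is only exponentially stable. If $N\ge4$ and $\om$ is Diophantine, there is also an unstable example that is polynomial in all these variables.}
\medskip

The same formula attains the time \eqref{sticky}, up to the constant $c$, for suitable Diophantine frequencies. Three degrees of freedom is the minimum, since for $N=2$ a Diophantine torus with definite twist is stable by KAM theory. Precise statements are in Section~\ref{s:stat}.

\section{Description of the construction}

We couple a periodically forced rotator $(x,r_1)$ with a free rotator $(y,r_2)$. The diffusive orbits stay in a resonance $p/q$ of the first factor, close to $r_1=0$, while $r_2$ travels from $0$ to $1$.

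\subsection*{The energy as a small parameter}
As in Arnold's example \cite{A}, the coupling must be exponentially small with respect to the width $\de$ of the resonance. No fixed coupling is small enough for all $p/q$. In \cite{F,FPSS} small parameters are supplied by additional conserved actions. We use that idea, but with the energy as the parameter, so that no degree of freedom is added.

\subsection*{One potential for all the resonances}
With a fixed formula we cannot adjust a harmonic at each resonance. We use Poisson kernels instead. Their singularities are poles, so the resonant harmonic is given by first order averaging as soon as the potential is polynomially small in $1/q$. Poles play a similar role in \cite{DGJS}. We obtain a pendulum of known size at each resonance.

We do not compute the splitting of its separatrices. An orbit crossing from one saddle to the next has a point at distance about $\de$ from the rest of the orbit, much like the isolated points of Herman's mechanism \cite{MS,FS}. Hence some harmonic of order at most $\de^{-C}$ acts on the splitting. This is a quantitative form of Zehnder's argument \cite{Z}. The two phases prevent the other harmonics from cancelling that one.

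\subsection*{Diffusion by a choice between two itineraries}
At regular times we let the first factor choose between waiting at a saddle and passing through $q$ successive saddles. Both choices end at the same place, because the second adds exactly $1$ to $x$. This integer shift and a residue computation show that the difference of the two actions depends on the phase $y$, for \emph{every} frequency of $y$. Each choice is then non-minimizing at some phase, and Mather's device of changing the cohomology class \cite{Ma} applies. The resonances of the second factor need no separate treatment. Related mechanisms appear in \cite{Be,Mo,GT}.

\subsection*{What is not proved}
The examples are special, and we make no claim about generic Hamiltonians or about a set of tori of positive measure. For $N=3$ the escaping orbits lie on energy levels close to that of the torus. For $N\ge4$ they can be put on the same level.

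\subsection*{Plan of the paper}
Section~\ref{s:brick} reduces the theorems to a statement about one resonance. That statement is proved in Sections~\ref{s:pend} (averaging), \ref{s:split} (splitting) and \ref{s:diff} (diffusion). The appendix recalls an estimate on small values of analytic functions.

\section{Statements}\label{s:stat}

\subsection{Notations}
We use the supremum norm on the actions. The \emph{escape time} $\Theta_H(\rho)$ is the infimum of the times in which an orbit of $H$ goes from $\{|I|\le\rho\}$ to $\{|I|\ge1\}$. If it is finite for all $\rho>0$, the torus is Lyapunov unstable. We use the two kernels
\[
f(x)=\frac{63}{65-16\cos2\pi x}=\sum_{k\in\Z}8^{-|k|}\ex^{2\pi ikx},\qquad
g(x)=\frac{3}{5-4\cos2\pi x}=\sum_{k\in\Z}2^{-|k|}\ex^{2\pi ikx}.
\]
With $\sig=\frac{\ln2}{2\pi}$, the poles of $g$ are $\Z\pm i\sig$ and those of $f$ are $\Z\pm3i\sig$.

Up to the action of $GL(3,\Z)$ and a positive factor, every non-zero vector of $\R^3$ has the form
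\begin{equation}\label{om}
\om=(\om_1,\om_2,1),\qquad \om_1\in[0,\tfrac12],\quad \om_2\in[1,2].
\end{equation}
An irreducible fraction $\al=p/q$ with $p\ge0$ and $q\ge1$ is \emph{admissible} if
\[
0<\ka\le 1/q,\qquad\text{where }\ka=|\al-\om_1|.
\]

\subsection{Three degrees of freedom}
The angles are $(x,y,t)$ and the actions are $I=(r_1,r_2,s)$. For $(a,b)\in\T^2$ set
\begin{gather*}
h_0=\om_1r_1+\om_2r_2+\tfrac12(r_1^2+r_2^2)+r_1^{20}f(x)f(t),\\
K=s+h_0,\qquad U=f(x+a)f(t+b),\qquad V=r_1\,g(y)g(t),
\end{gather*}
and
\begin{equation}\label{H}
H=K+K^2+K^3U+K^4V.
\end{equation}
Then $H=\om\cdot I+\frac12(r_1^2+r_2^2)+(\om\cdot I)^2+O(|I|^3)$. Thus $\cT_0$ has frequency $\om$ and positive definite twist.

\begin{thm}\label{main}
There is an absolute constant $A$ with the following property. For every $\om$ as in \eqref{om} and almost every $(a,b)$, all but finitely many admissible fractions satisfy
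\begin{equation}\label{bound}
\Theta_H(2\ka)\le\exp\big((2^q/\ka)^A\big).
\end{equation}
\end{thm}

\begin{cor}\label{cor}
Let $\om$ and $(a,b)$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item[(1)] Suppose that, for some $c>0$, infinitely many fractions satisfy $0<|\om_1-p/q|\le\ex^{-cq}$. Then, for some $C$, one has $\Theta_H(\rho)\le\exp(\rho^{-C})$ along a sequence $\rho\to0$.
\item[(2)] Suppose that $\tau\ge1$ and that, for some $C$, infinitely many fractions satisfy $0<|\om_1-p/q|\le Cq^{-\tau-1}$. Then, for some $C'$, one has $\Theta_H(\rho)\le\exp\exp(C'\rho^{-1/(\tau+1)})$ along a sequence $\rho\to0$.
\item[(3)] In all cases $\Theta_H(\rho)\le\exp\exp(C/\rho)$ for all small $\rho$, so $\cT_0$ is Lyapunov unstable.
\end{enumerate}
\end{cor}

\begin{proof}
For (1) and (2) take $\rho=2\ka$ in \eqref{bound}. For (3) take a prime $q\in[2/\rho,5/\rho]$ and an admissible $p/q$ with $\ka\ge1/(2q)$.
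\end{proof}

In case (1) the vector $\om$ is non-resonant for all but countably many $\om_2$. This answers \cite[Question 1]{FS} in the analytic class.

For $\tau>2$, choose $\om_1$ whose continued fraction denominators satisfy $q_{n+1}\asymp q_n^\tau$. For almost every $\om_2$ the vector $\om$ is then Diophantine with exponent $\tau$, and (2) matches \eqref{sticky}.

\subsection{Trigonometric polynomials}

\begin{thm}\label{poly}
Let $N\ge4$ and let $\om=(\om_1,\dots,\om_{N-1},1)$ be Diophantine, with $\om_1,\om_2$ as in \eqref{om}. There is a Hamiltonian $H'$, polynomial in the actions and trigonometric polynomial in the angles, of degrees independent of $\om$, such that:
\begin{enumerate}
\item[(1)] $\cT_0$ is invariant, and the flow on it is analytically conjugate to the linear flow $\om$;
\item[(2)] $\partial_I^2H'$ is positive definite at every point of $\cT_0$;
\item[(3)] \eqref{bound} holds for $H'$ and all but finitely many admissible fractions, with orbits in the energy level of $\cT_0$.
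\end{enumerate}
\end{thm}

Property (2) survives the cotangent lift of the conjugacy in (1). So this torus is a KAM torus with positive definite twist.

\begin{rem}\label{rem}
Theorem~\ref{main} extends to any $N\ge3$ by adding $\sum_{i=3}^{N-1}(\om_ir_i+\frac12r_i^2)$ to $K$. For $N\ge5$ one can also put $a=r_3$ and $b=r_4$. The formula then has no free parameter, and \eqref{bound} holds for every $\om$, with $\Theta_H(C\ka)$ on the left.
\end{rem}

\section{The main building brick: diffusion along one resonance}\label{s:brick}

We consider families of time-periodic Hamiltonians on $\T^2\times\R^2$ of the form
\begin{equation}\label{fam}
h^\mu=h_0+\mu^3U+\mu^4R_\mu(x,t)+\mu^4V+\mu^5R'_\mu(x,y,t,r_1).
\end{equation}
Here $R_\mu$ is real analytic, and is holomorphic and bounded in $(\mu,x,t)$ for $|\mu|<\mu_0$ and $|\Im x|,|\Im t|<5\sig/2$. The real function $R'_\mu$ is bounded in $C^3(\T^3\times[-1,1])$. The bounds are uniform in $\mu,a,b$. To an admissible fraction we attach
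\[
\de=\ka^{10}\,8^{-(p+q)/2}.
\]

\begin{prop}\label{brick}
There is an absolute constant $A_0$ with the following property. For every admissible $\al$ with $q$ large enough there is a set $\cB_\al\subset\T^2$ of measure at most $\de$ such that, if $(a,b)\notin\cB_\al$, then for some $\mu\in(0,\de)$ the Hamiltonian $h^\mu$ has an orbit on $[0,t_*]$ with
\[
|r_1(t)|\le\tfrac32\ka,\qquad r_2(0)=0,\qquad r_2(t_*)\ge1,\qquad t_*\le\exp(\de^{-A_0}).
\]
\end{prop}

\subsection{Proof that Proposition~\ref{brick} implies Theorem~\ref{main}}
For small $\mu$ and bounded complex $U,V$, the equation $K+K^2+K^3U+K^4V=\mu+\mu^2$ has a holomorphic solution $K=k(\mu,U,V)$ near $0$, with
\[
k(\mu,U,0)=\mu-\mu^3U+O(\mu^4),\qquad k(\mu,U,V)=k(\mu,U,0)-\mu^4V+O(\mu^5).
\]
So, for $|r_1|\le1$, the level $\{H=\mu+\mu^2\}$ contains the hypersurface $\{s+h^\mu=\mu\}$, where $h^\mu=h_0+\mu-k$ has the form \eqref{fam}. On it $\dot t=\partial_sH=1+O(\mu)$, and the orbits of $H$ parametrized by $t$ are those of $h^\mu$.

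The orbit of Proposition~\ref{brick} starts at $s=\mu-h^\mu$, hence at $|I|\le2\ka$. For large $q$ we have $1/\de\le(2^q/\ka)^{10}$, which gives \eqref{bound}. The sum of $\de$ over the admissible fractions is finite, so almost every $(a,b)$ lies in only finitely many $\cB_\al$. \qed

\medskip
For Remark~\ref{rem}, note that $r_3,r_4$ are conserved and that $[0,\ka]^2\not\subset\cB_\al$, since $\de<\ka^2$.

\subsection{Proof that Proposition~\ref{brick} implies Theorem~\ref{poly}}
Take $R_\mu=R'_\mu=0$, and take $(a,b)$ in only finitely many $\cB_\al$. Let $Q>0$ be the product of the denominators of $f(x)$, $f(t)$, $f(x+a)$, $f(t+b)$, $g(y)$ and $g(t)$. Let $c_0$ be the mean of $Q^{-2}$. Put
\[
G=s+h_0+\sum_{i=3}^{N-1}\big(\om_ir_i+\tfrac12r_i^2\big)+r_3^3U+r_3^4V,\qquad H'=c_0Q^2(G+G^2).
\]
Then $H'$ is a polynomial of the required kind. Its quadratic part in $I$ is $c_0Q^2\big(\frac12\sum r_i^2+(\om\cdot I)^2\big)$, which gives (2).

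On $\{G=0\}$ the vector field of $H'$ is $c_0Q^2$ times that of $G$. Since $\om$ is Diophantine, the equation $\om\cdot\nabla u=(c_0Q^2)^{-1}-1$ has an analytic solution, and $\theta\mapsto\theta+u(\theta)\om$ is the conjugacy in (1). Finally $r_3$ is conserved. Taking $r_3=\mu$, the other additional actions equal to $0$, and $s$ such that $G=0$, we get (3) from Proposition~\ref{brick}. \qed

\medskip
It remains to prove Proposition~\ref{brick}. From now on $q$ is large and $o(1)$ refers to $q\to\infty$. The constants $c,C>0$ may change from line to line and do not depend on $\al,a,b$. Those occurring as powers of $\de$ are absolute. We write $O(\de^\infty)$ for a quantity that is $O(\de^n)$ for every $n$. We will often use
\[
q\le1/\ka,\qquad \al\le\tfrac12+\tfrac1q,\qquad \ex^{-C/\ka}\le\de\le\ka^{10}.
\]

\section{A pendulum at every resonance}\label{s:pend}

\subsection{Averaging close to the poles}
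Let $d=\al-\om_1$ and $J=r_1-d$. Up to a constant, the first factor of $h_0$ is
\[
\al J+\tfrac12J^2+P,\qquad P=(d+J)^{20}f(x)f(t).
\]
We denote by $[F]=\frac1q\int_0^qF(x+\al u,J,t+u)\dd u$ the resonant part of a function $F$. For $1\le j\le3$ let
\[
\mathcal D_j=\big\{|\Im x|<3\sig-j\ka,\ \ |J|<(5-j)\ka^9,\ \ |\Im t|<3\sig-\ka\big\}.
\]
The poles of $f$ are simple, so $|P|\le C\ka^{18}$ on $\mathcal D_1$.

\begin{lemma}\label{avg}
There is a real analytic symplectic change $\Phi=\mathrm{Id}+(\chi_1,\chi_2)$ of the variables $(x,J)$, with $\chi_1,\chi_2$ of period $1$ in $x$ and $t$, which transforms the first factor into $\al J+Z+P_*$. Here $Z=[Z]$, and on $\mathcal D_3$
\[
|\chi_1|\le C\ka^8,\quad|\chi_2|\le C\ka^{16},\quad\big|Z-\tfrac12J^2-[P]\big|\le C\ka^{25},\quad|P_*|\le\exp(-\ka^{-3}).
\]
\end{lemma}

\begin{proof}
This is the averaging scheme of \cite{N,LN}. Consider $\al J+Z+F$ on $\mathcal D_j$, with $Z=[Z]$ and $\|Z\|+\|F\|\le C\ka^{18}$. The function
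\[
S=\frac1q\int_0^qu\,(F-[F])(x+\al u,J,t+u)\dd u
\]
solves $(\al\partial_x+\partial_t)S=F-[F]$, and $\|S\|\le\|F\|/\ka$. The time-one map of $S$, with $t$ frozen, transforms the Hamiltonian into $\al J+(Z+[F])+F'$. Here $F'$ is an average of Poisson brackets of $S$ with functions of size $C\ka^{18}$. By Cauchy's estimates, on $\mathcal D_{j+\ell}$,
\[
\|F'\|\le \frac{C\ka^{18}\|S\|}{(\ell\ka)(\ell\ka^9)}\le C\ell^{-2}\ka^7\|F\|.
\]
The map moves $x$ by at most $C\|F\|/(\ell\ka^{10})$ and $J$ by at most $C\|F\|/(\ell\ka^2)$. It is well defined when $\ell^{-2}\ka^7$ is small.

Apply this once with $\ell=1$, which leaves a remainder $O(\ka^{25})$. Then apply it $n=\lceil\ka^{-3}\rceil$ times with $\ell=1/n$. Each of these steps multiplies the remainder by at most $C\ka<1/\ex$. Summing the corrections gives the estimates.
\end{proof}

Write $Z=\sum_nZ_n(J)\ex^{2\pi in(qx-pt)}$ and $\lambda=8^{-(p+q)}$. Since $(p+q)\ka\le2$, estimating the Fourier coefficients on $\mathcal D_3$ gives
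\[
Z_0=\tfrac12J^2+\ka^{20}+O(\ka^{25}),\qquad Z_n=(d+J)^{20}\lambda^{|n|}+O\big(\ka^{25}(C\lambda)^{|n|}\big)\quad(n\neq0).
\]
So $Z_0$ has a real critical point $J_*=O(\ka^{16})$, near which $Z_0''=1+o(1)$. Also $Z_{\pm1}=\de^2(1+o(1))$. Starting from the coordinates given by $\Phi$, we introduce the slow variables
\[
X=qx-pt,\qquad Y=(J-J_*)/\de,\qquad\tau=q\de t.
\]
(The Diophantine exponent will not appear again.) The Hamiltonian $\al J+Z$ becomes
\[
\cN(X,Y)=\de^{-2}\big(Z-Z_0(J_*)\big)=\tfrac12Y^2+2\cos2\pi X+o(1),
\]
uniformly on each fixed domain $|\Im X|,|Y|\le C$. We now add the terms of \eqref{fam} that do not involve $y$. For complex $|\mu|\le\de$ and $|\Im t|\le2\sig$ we obtain
\begin{equation}\label{slow}
\cH^\mu=\cN+\de^{-2}\big(P_*+(\mu^3U+\mu^4R_\mu)\circ\Phi\big)=\cN+O(\de^\infty)+O(|\mu|^3\de^{-2}).
\end{equation}

This function is invariant under the translations of $(X,t)$ by $(q,0)$ and $(-p,1)$. In particular it has period $q$ in $t$. Let $n_0\in[0,q)$ satisfy $pn_0\equiv-1\pmod q$. Then $\cH^\mu$ is invariant under
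\begin{equation}\label{sym}
(X,t)\mapsto(X+1,t+T)\qquad\text{for every integer }T\equiv n_0\pmod q.
\end{equation}
Every function of the original coordinates has the same invariances.

\subsection{Saddles and passages}

\begin{lemma}\label{hyp}
The system $\cH^\mu$ has, for each $k\in\Z$, a hyperbolic solution $\Gamma_k$ near $(k,0)$, of period $q$ in $t$. Moreover:
\begin{enumerate}
\item[(1)] The unstable manifold of $\Gamma_0$ contains a graph $Y=Y^u(X,t)$ over $[-\frac14,\frac34]$. The stable manifold of $\Gamma_1$ contains a graph $Y=Y^s(X,t)$ over $[\frac14,\frac54]$. Both are holomorphic in $|\mu|<\de$ and in $X$ on a fixed complex neighbourhood, where they equal $2\sqrt2\sin\pi X+o(1)$. Solutions on them converge to $\Gamma_0$, resp.\ $\Gamma_1$, at a uniform exponential rate in $\tau$.
\item[(2)] Let $\mu$ be real, $\xi,\xi'\in[\frac13,\frac23]$, and $T\equiv n_0\pmod q$ with $q\de T$ large. There is a locally unique solution with $X(0)=\xi$ and $X(T)=1+\xi'$, called a \emph{passage}, with the following properties. Up to $O(\ex^{-cq\de T})$, its first half is the solution on $Y^s$ through $\xi$, and its second half is the translate by \eqref{sym} of the solution on $Y^u$ through $\xi'$. The linearized boundary value problem, in the time $\tau$, has a uniformly bounded inverse for the supremum norm.
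\end{enumerate}
\end{lemma}

\begin{proof}
These are the stable manifold theorem and Shilnikov's lemma \cite{Sh}. They only require the vector field to be $C^2$-close to that of the pendulum in $(X,Y)$, uniformly in $\tau$. The fast time dependence is therefore harmless.

Let us check the invertibility in (2). Along a half separatrix of the pendulum, the variational equation has an exponential dichotomy. Its bounded solutions are the multiples of the velocity, whose $X$-component does not vanish at the end point. So the half-line problem with $X$ prescribed at the end point has a bounded inverse. Gluing two such inverses with slowly varying cut-offs gives an approximate inverse, hence an inverse, on a long interval. This persists under small perturbations. The two asymptotic solutions, joined in the middle, solve the problem up to $O(\ex^{-cq\de T})$, and the contraction principle applies.
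\end{proof}

\section{Isolated heteroclinic points}\label{s:split}

Let $D(\xi)=Y^u(\xi,0)-Y^s(\xi,0)$ for $\xi\in[\frac13,\frac23]$, and put
\[
\beta=\exp(-\de^{-4}).
\]
We will not need a transverse heteroclinic point. A change of sign of $D$ on a very short interval is enough.

\begin{prop}\label{split}
There is a set $\cB_\al\subset\T^2$ of measure at most $\de$ such that, if $(a,b)\notin\cB_\al$, there are $\mu$ and $\Xi=[\xi_-,\xi_+]\subset[\frac13,\frac23]$ with
\[
\exp(-\de^{-C})\le\mu\le\beta^2,\qquad\xi_+-\xi_-\le\beta^2,\qquad\pm D(\xi_\pm)\ge\mu^{7/2}.
\]
\end{prop}

By Lemma~\ref{hyp} and Cauchy's estimates, for $|\mu|\le\de/2$,
\begin{equation}\label{Dexp}
D=D_0+\mu^3D_1+O(\mu^4\de^{-4}),\qquad|D_0|\le1,\quad|D_1|\le\de^{-3}
\end{equation}
on a fixed complex neighbourhood of $[\frac13,\frac23]$. In fact $D_0=O(\de^\infty)$, because the separatrices of $\cN$ coincide.

\subsection{The effect of the phases}

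\begin{lemma}\label{phase}
Outside a set $\cB_\al$ of measure at most $\de$, one has $|D_1(\frac12)|\ge\exp(-\de^{-C})$.
\end{lemma}

\begin{proof}
\textbf{a)} For $\mu=0$, consider the broken solution with $X(0)=\xi$ that lies on $Y^u$ for $t<0$ and on $Y^s$ for $t>0$. Let
\[
\sx(t)=x+\chi_1(x,J,t),\qquad x=X/q+\al t,
\]
be its angle in the original coordinates, and let $w=\partial_\xi\sx$. We evaluate everything at $\xi=\frac12$.

Let a prime denote the derivative of the broken solution with respect to the coefficient $\mu^3$ of $U$. The quantity $\partial_\xi X\,Y'-\partial_\xi Y\,X'$ has $\tau$-derivative $-\de^{-2}\partial_xU(\sx,t)w$. It vanishes at $\pm\infty$ and equals $Y'$ at $t=0^\pm$. Hence
\begin{equation}\label{mel}
D_1(\tfrac12)=-\frac q\de\,\Lambda(U),\qquad\text{where }\Lambda(u)=\int_\R\partial_xu(\sx(t),t)\,w(t)\dd t.
\end{equation}
Since $w$ decays exponentially in $\tau$, we have $|\Lambda(u)|\le\de^{-C}\|u\|_{C^1(\T^2)}$.

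\step{b} We claim that, for $t\in[\frac14,\frac34]$ and $n\in\Z\setminus\{0\}$,
\begin{equation}\label{isol}
\operatorname{dist}\big(\sx(t+n)-\sx(t),\Z\big)\ge c\de.
\end{equation}
Let $\Delta X,\Delta Y$ be the increments between $t$ and $t+n$, so that $|\Delta X|\le\frac12+o(1)$. On the real domain $\partial_x\chi_1=o(1)$ and $\partial_Y\chi_1=O(\de/\ka)=o(1/q)$. If $q\nmid n$, the increment $(\Delta X+pn)/q$ of $x$ is at distance at least $1/(3q)$ from $\Z$, while $\Delta Y=O(1)$. If $q\mid n$, this distance is $|\Delta X|/q$. Since $dX/d\tau$ is bounded below away from the saddles, $|\Delta X|\ge cq\de$. Also $|\Delta Y|\le C|\Delta X|+|D_0(\frac12)|\le C|\Delta X|$. In both cases \eqref{isol} follows.

\step{c} Let $\psi\ge0$ be smooth, supported in $[-1,1]$ and equal to $1$ near $0$. The formula
\[
u(x,t)=(x-\sx(t))\,\psi\big(\de^{-2}(x-\sx(t))\big)\,\psi(4t-2),
\]
extended periodically, defines a function on $\T^2$ with $\|u\|_{C^5}\le\de^{-C}$. By \eqref{isol}, only the times $t\in[\frac14,\frac34]$ contribute to $\Lambda(u)$. For these $w=(1+o(1))/q$, so $\Lambda(u)\ge c/q$.

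Expand $u$ in Fourier series. The harmonics of order larger than $M$ contribute at most $\de^{-C}M^{-2}$ to $\Lambda(u)$. Thus there is $k\in\Z^2$ with
\[
|k|\le\de^{-C},\qquad\big|\Lambda(\ex^{2\pi i(k_1x+k_2t)})\big|\ge\de^C.
\]
By \eqref{mel}, the $k$-th Fourier coefficient of $(a,b)\mapsto D_1(\frac12)$ has modulus at least $8^{-|k_1|-|k_2|}\de^C\ge\exp(-\de^{-C})$. The same lower bound holds for the value of this function at some point $(a_0,b_0)$. The function is holomorphic and bounded by $\de^{-C}$ for $|\Im a|,|\Im b|<\sig$. Apply Lemma~\ref{cartan} with $\eta=\de/2$, first in $a$ for $b=b_0$, and then in $b$ for each non-exceptional $a$.
\end{proof}

\subsection{Proof of Proposition~\ref{split}}

\step{a} We first choose $\mu$ so that
\begin{equation}\label{small}
E=\big\{\xi\in[\tfrac13,\tfrac23]:|D(\xi)|<\mu^{7/2}\big\}\quad\text{has measure at most }\beta^2.
\end{equation}
By Lemmas~\ref{phase} and~\ref{cartan}, there is $\mu_1=\exp(-\de^{-C})\le\beta^2$ such that $|D_1|\ge\mu_1^{1/3}$ outside a set of measure $\beta^2$. If $|D_0|\le\mu_1^4$ on $[\frac13,\frac23]$, then \eqref{Dexp} gives \eqref{small} with $\mu=\mu_1$.

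Otherwise Lemma~\ref{cartan} applies to $D_0$. It gives $\mu=\exp(-\de^{-C})\le\mu_1$ such that $|D_0|\ge\mu$ outside a set of measure $\beta^2$. Again \eqref{small} follows from \eqref{Dexp}. The value of $\mu$ is fixed from now on.

\step{b} Since the graphs are invariant, $Y^u$ and $Y^s$ have primitives $S^u,S^s$ in $X$, of period $q$ in $t$, such that $\partial_\tau S^{u,s}+\cH^\mu(X,Y^{u,s},t)$ are constants. These constants are the means of $\cH^\mu-Y\,dX/d\tau$ along $\Gamma_0$ and $\Gamma_1$. They are equal by \eqref{sym}. Therefore, along a solution on $Y^s$,
\[
\frac{d}{d\tau}(Y^u-Y^s)=O(|Y^u-Y^s|),\qquad\frac d{d\tau}(S^u-S^s)=O(|Y^u-Y^s|^2).
\]
Let $F(\xi)$ be the value of $X$ at $t=q$ on the solution starting at $(\xi,Y^s(\xi,0))$. Near $\frac12$ the map $F$ is increasing and $F(\xi)-\xi\asymp q^2\de$. We obtain
\begin{equation}\label{flux}
|D(F\xi)|\asymp|D(\xi)|,\qquad\Big|\int_\xi^{F\xi}D\,\Big|\le C\,(F\xi-\xi)\,D(\xi)^2.
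\end{equation}

\step{c} Let $m$ be the minimum of $|D|$ on $[\frac12,F^2(\frac12)]$, attained at $\xi_0$. This interval contains $[\xi_0,F\xi_0]$ or $[F^{-1}\xi_0,\xi_0]$. If $m>0$, then \eqref{flux} gives $m\le Cm^2$, which contradicts $D=o(1)$. So $D(\xi_0)=0$.

By \eqref{flux}, $D$ has zero integral on $[\xi_0,F\xi_0]$ and on $[F\xi_0,F^2\xi_0]$. Both intervals are much longer than $\beta^2$. By \eqref{small}, $D$ takes a value $\le-\mu^{7/2}$ on the first and a value $\ge\mu^{7/2}$ on the second. Between these two points there is a component $(\xi_-,\xi_+)$ of $E$ with $D(\xi_\pm)=\pm\mu^{7/2}$. \qed

\medskip
From now on $S^{u,s}$ and $Y^{u,s}$ are evaluated at $t=0$, and $\Psi=S^u-S^s$. Since $\Psi'=D$, the minimum of $\Psi$ on $\Xi$ is attained at an interior point $\xi_*$. Through $\xi_*$ passes a heteroclinic solution $\zeta$ from $\Gamma_0$ to $\Gamma_1$.

\section{Coupling and diffusion}\label{s:diff}

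Define the integers
\[
T_0=q\big\lceil\de^{-2}|\ln\mu|\big\rceil,\qquad L=n_0+400q^2T_0.
\]
Then $L\le\de^{-C}$. For $T\ge T_0$ the error $\ex^{-cq\de T}$ in Lemma~\ref{hyp} is $O(\mu^{10})$. Since $\mu=O(\de^\infty)$, \eqref{slow} gives $\Gamma_k=(k+X_*,Y_*)+O(\de^\infty)$, where $(X_*,Y_*)=o(1)$ is a saddle of $\cN$.

\subsection{The two itineraries have different effects}

Let $\varrho_\zeta(t)$ and $\varrho_k(t)$ be the original action $r_1$ along $\zeta$ and $\Gamma_k$. For $T\equiv n_0\pmod q$ put
\[
\varphi(t)=\sum_{m=1}^q(\varrho_\zeta-\varrho_0)(t-mT).
\]
By \eqref{sym}, $\varrho_1(t)=\varrho_0(t-T)$, and $\varrho_0$ has period $q$. So the sum telescopes as $t\to+\infty$, and $\varphi$ decays exponentially at both ends. This remains true in the strip $|\Im t|\le2\sig$. Indeed, the solutions extend to that strip, because its width in the time $\tau$ is $O(q\de)$.

\begin{lemma}\label{osc}
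For every $v\in[1,4]$ there is $T\equiv n_0\pmod q$, with $T_0\le T\le101qT_0$, such that
\[
B(y)=\int_\R\varphi(t)\,g(y+vt)\,g(t)\dd t
\]
satisfies $\max B-\min B\ge4\beta$.
\end{lemma}

\begin{proof}
\textbf{a)} Dirichlet's theorem, applied to $\lceil1/\de\rceil v$, gives an integer $j\in[\de^{-1},2\de^{-3}]$ with $jv\in\vartheta+\Z$ and $|\vartheta|\le\de^2$. It also gives $1\le k\le100q$ with $\operatorname{dist}(k\vartheta T_0,\Z)\le1/(100q)$. Take $T=n_0+kT_0$. Then
\begin{equation}\label{sync}
\operatorname{dist}(m\vartheta T,\Z)\le1/50\qquad(1\le m\le q).
\end{equation}
The $j$-th Fourier coefficient of $B$ is $\hat B(j)=2^{-j}\int\varphi(t)g(t)\ex^{2\pi ijvt}\dd t$. Move the contour to $\Im t=2\sig$. The residue of $g$ at each pole $n+i\sig$ is $1/(2\pi i)$, so
\[
\hat B(j)=2^{-j(1+v)}\big(M+O(2^{-jv}\de^{-C})\big),\qquad M=\sum_{n\in\Z}\varphi(n+i\sig)\,\ex^{2\pi i\vartheta n}.
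\]
The error is $o(1)$ because $j\ge1/\de$. We will show that
\begin{equation}\label{M}
M=\frac1q\sum_{m=1}^q\ex^{2\pi im\vartheta T}+o(1).
\end{equation}
With \eqref{sync} this gives $|M|\ge\frac12$. Hence $|\hat B(j)|\ge2^{-5j-2}\ge4\beta$, which proves the lemma.

\step{b} Up to $O(\de^\infty)$ we may restrict the sum to $0\le n\le L$. In that range errors $O(\de^\infty)$ in each term are negligible. Let $(X_n,Y_n)=\zeta(n-mT+i\sig)+(m,0)$, where $m\in\{1,\dots,q\}$ makes $|n-mT|$ smallest. Consider the expression of $r_1$ at time $n+i\sig$:
\begin{equation}\label{r1}
d+J_*+\de Y+\chi_2\big(X/q+\al(n+i\sig),\,J_*+\de Y,\,i\sig\big).
\end{equation}
Up to $O(\de^\infty)$, $\varphi(n+i\sig)$ is its value at $(X_n,Y_n)$ minus its value at $(1+X_*,Y_*)$. The sequence $(X_n,Y_n)$ has total variation $O(q)$. The sum of its distances to the set of saddles $(\Z+X_*,Y_*)$ is $O(1/\de)$.

For each $m$, the term $\de Y$ contributes $\ex^{2\pi im\vartheta T}/q$ times a Riemann sum of step $q\de$ for $\int(Y-Y_*)\dd\tau$ along $\zeta$. The remaining phase factor is $1+O(\de|\tau|)$. For the pendulum this integral is $\int dX=1$. By dominated convergence, $\de Y$ contributes the right-hand side of \eqref{M}.

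\step{c} It remains to show that $\chi_2$ contributes $o(1)$. Expanding it in its first variable, we write the last term of \eqref{r1} as $\sum_{l\in\Z}F_l(X,Y)\ex^{2\pi il\al n}$. By Lemma~\ref{avg}, for $|\Im X|\le1$ and bounded $Y$, the function $F_l$ and its first derivatives are bounded by
\[
C\ka^{16}\gamma^{|l|},\qquad\gamma=2^{\al-3}\ex^{C/q}<\tfrac12.
\]
If $q\nmid l$, the partial sums of $\ex^{2\pi i(l\al+\vartheta)n}$ are $O(q)$. By summation by parts these $l$ contribute $O(q^2\ka^{16})$ in total.

If $q\mid l$, then $F_l$ has period $1$ in $X$ and takes the same value at all the saddles. Its contribution is at most $C\de^{-1}\operatorname{Lip}F_l$. Since $5p\le3q$,
\[
\ka^{16}\gamma^q\le C\ka^{16}\,2^{p-3q}\le C\ka^{16}\,8^{-(p+q)/2}=C\ka^6\de.
\]
So the non-zero multiples of $q$ contribute $O(\ka^6)$. Finally $F_0$ depends only on $J_*+\de Y$, so $\operatorname{Lip}F_0\le C\ka^7\de$. This proves \eqref{M}.
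\end{proof}

\subsection{The action of a block}

Put $\nu=\om_2+r_2$ and $W=(V+\mu R'_\mu)\circ\Phi$. The orbits of $h^\mu$ are the extremals of
\begin{equation}\label{form}
\frac\de q\big(Y\dd X-\cH^\mu\dd\tau\big)+\nu\dd y-\big(\tfrac12\nu^2+\mu^4W\big)\dd t.
\end{equation}
Fix $T$ as in Lemma~\ref{osc}. A \emph{block of type $0$} is the time interval $[0,L]$ with the nodes $0,L$. A \emph{block of type $1$} has the nodes $0,T,2T,\dots,qT,L$. We denote the nodes by $t_0<\dots<t_\ell$. In both cases $t_{i+1}-t_i\ge T_0$ and $t_{i+1}-t_i\equiv n_0\pmod q$.

Let $\varrho^\eps(t)$ be the action $r_1$ along the chain of passages of $\cH^\mu$ with $X(t_i)=i+\xi_*$, for the block of type $\eps$. By Lemma~\ref{hyp},
\[
\varrho^\eps(t)=\varrho_\zeta(t)+\sum_{i=1}^\ell(\varrho_\zeta-\varrho_0)(t-t_i)+O(q\mu^{10}).
\]
Hence
\begin{equation}\label{diffr}
\int_0^L|\varrho^1-\varrho^0-\varphi|\dd t+\int_{\R\setminus[0,L]}|\varphi|\dd t=O(\mu^9).
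\end{equation}

\begin{lemma}\label{block}
Let $\eps\in\{0,1\}$, $\xi_0,\dots,\xi_\ell\in\Xi$, $y\in\R$ and $v\in[0,5]$. There is a broken orbit of $h^\mu$, depending $C^1$ on these data, with
\[
X(t_i)=i+\xi_i,\qquad y(0)=y,\qquad y(L)=y+Lv,
\]
in which only $Y$ may jump, and only at the nodes. Up to $O(\mu^4\de^{-C})$, it satisfies $Y(t_i^-)=Y^u(\xi_i)$ and $Y(t_i^+)=Y^s(\xi_i)$. Its action has period $1$ in $y$ and equals
\begin{multline*}
\mathcal S^\eps=C_\eps+\frac\de q\Big(S^u(\xi_\ell)-S^s(\xi_0)+\sum_{0<i<\ell}\Psi(\xi_i)\Big)+\tfrac12Lv^2\\
-\mu^4\int_0^L\varrho^\eps(t)\,g(y+vt)\,g(t)\dd t+o(\mu^4\beta),
\end{multline*}
where $C_\eps$ does not depend on $(\xi_i),y,v$, and the error is uniform.
\end{lemma}

\begin{proof}
Replace $\mu^4W$ by $uW$ in \eqref{form}, with $0\le u\le\mu^4$. For $u=0$ the solution is a chain of passages together with the uniform motion $y+vt$. The partial derivatives of the action of a passage are its end momenta, with the usual signs. By Lemma~\ref{hyp}, the action for $u=0$ is therefore given by the first line of the formula, up to $O(\mu^{10})$.

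The linearized boundary value problem has an inverse of norm at most $\de^{-C}$. This follows from Lemma~\ref{hyp} for $(X,Y)$ and from $L\le\de^{-C}$ for $(y,\nu)$. By the contraction principle the solution continues up to $u=\mu^4$ and moves by $O(\mu^4\de^{-C})$.

The $u$-derivative of the action is $-\int W\dd t$ along the solution. Since $|\xi_i-\xi_*|\le\beta^2$ and $\mu\le\beta^2$, we have $W=\varrho^\eps(t)g(y+vt)g(t)+O(\beta^2\de^{-C})$ there. Finally $L\beta^2\de^{-C}=o(\beta)$.
\end{proof}

Both types end at $X\equiv1+\xi_\ell\pmod q$, and $L\equiv n_0\pmod q$. By \eqref{sym}, blocks can thus be concatenated in any order, and the type of one block does not affect the others.

\subsection{Proof of Proposition~\ref{brick}}

\step{a} Let $\Delta=\mu^4\beta$, $n=\lceil1/\Delta\rceil$ and $c_k=\om_2+k\Delta$ for $0\le k\le n$. Apply Lemma~\ref{osc} with $v=c_k$. It gives the value of $T$ for the $k$-th block, which occupies $[kL,(k+1)L]$, and a function $B_k$. Let $\eta_k^0$ be a maximum point of $B_k$, let $\eta_k^1$ be a minimum point, and let $m_k$ be the average of the two extreme values.

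A \emph{configuration} consists of the types $\eps_k$, a value $\xi\in\Xi$ at each node, a point $y_0\in\T$, and velocities $v_k\in[0,5]$. At the very first and very last nodes we fix $\xi=\xi_*$. We put $y_{k+1}=y_k+Lv_k$. Let $\langle\cdot\rangle$ be the fractional part with values in $(0,1]$. Define
\[
\cA=\sum_{k=0}^n\big(\mathcal S_k^{\eps_k}-c_kLv_k+\eps_ke_k\big)-\Delta\sum_{k=1}^n\big\langle y_k-\eta_k^{\eps_k}\big\rangle,
\]
where $\mathcal S_k^\eps$ is the action of the $k$-th block, and
\[
e_k=C_0-C_1-\de\Psi(\xi_*)+\mu^4m_k,
\]
with the constants $C_0,C_1$ of that block. The function $\cA$ is lower semicontinuous on a compact set. We fix a minimizing configuration and show that it is an orbit.

\step{b} \emph{The velocities satisfy $|v_k-c_k|\le C\mu$.} With the types and the $\xi$'s fixed, Lemma~\ref{block} gives
\[
\cA=\mathrm{const}+\sum_k\big(\tfrac12L(v_k-c_k)^2+G_k(y_k,v_k)\big),
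\]
where $G_k=O(\mu^4L)$ has period $1$ in $y_k$. Let $n'=\lceil\mu^{-2}\rceil$. For $k\le i<k+n'$ replace $v_i$ by $c_i+u$, where $|u|\le1/(n'L)$ is chosen to leave $y_{k+n'}$ unchanged modulo $1$. If $k+n'>n$, stop at $i=n$ and take $u=0$. By minimality,
\[
\tfrac12L(v_k-c_k)^2\le\frac1{2n'L}+Cn'\mu^4L.
\]
This proves the claim. In particular $v_k$ is interior to $[0,5]$.

\step{c} \emph{For $k\ge1$ we have $y_k\ne\eta_k^{\eps_k}$ in $\T$.} Compare the two types of the $k$-th block with the same end data. By Lemma~\ref{block}, \eqref{diffr} and step b),
\[
\mathcal S_k^1+e_k-\mathcal S_k^0=\frac\de q\sum_{i=1}^q\big(\Psi(\xi_i)-\Psi(\xi_*)\big)-\mu^4\big(B_k(y_k)-m_k\big)+o(\Delta).
\]
The sum is non-negative, and it vanishes when all $\xi_i$ equal $\xi_*$.

Suppose $\eps_k=0$ and $y_k=\eta_k^0$. Passing to type $1$, with $\xi_i=\xi_*$ at the new nodes, lowers the first sum in $\cA$ by at least $2\Delta-o(\Delta)$. If $\eps_k=1$ and $y_k=\eta_k^1$, passing to type $0$ does the same. In both cases the last term of $\cA$ changes by at most $\Delta$. This contradicts minimality. So $\cA$ is $C^1$ near the minimizer.

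\step{d} \emph{There are no jumps.} At any node $t_i$ other than the very first and the very last,
\[
\frac{\partial\cA}{\partial\xi_i}=\frac\de q\big(Y(t_i^-)-Y(t_i^+)\big)=\frac\de q\big(D(\xi_i)+O(\mu^4\de^{-C})\big).
\]
By Proposition~\ref{split} this is negative at $\xi_-$ and positive at $\xi_+$. So $\xi_i$ is interior to $\Xi$, the derivative vanishes, and $Y$ is continuous.

Now use $y_0,\dots,y_{n+1}$ as independent variables. For $1\le k\le n$,
\[
0=\frac{\partial\cA}{\partial y_k}=\nu(kL^-)-\nu(kL^+)+c_k-c_{k-1}-\Delta=\nu(kL^-)-\nu(kL^+).
\]
So the minimizer is a true orbit of $h^\mu$.

\step{e} Let $t_*=(n+1)L$. The derivatives in $y_0$ and $y_{n+1}$ give $\nu(0)=c_0$ and $\nu(t_*)=c_n$. That is, $r_2(0)=0$ and $r_2(t_*)=n\Delta\ge1$. Along the whole orbit $r_1=d+O(\ka^{10})$. Finally $\mu\ge\exp(-\de^{-C})$ and $L\le\de^{-C}$ give $t_*\le\exp(\de^{-A_0})$. \qed

\appendix
\section{Small values of analytic functions}

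\begin{lemma}\label{cartan}
Let $\Omega$ be a complex neighbourhood of a compact interval $Q\subset\R$. There is $C=C(\Omega,Q)$ with the following property. Let $u$ be holomorphic on $\Omega$, with $|u|\le1$ and $\max_Q|u|\ge\ex^{-M}$, where $M\ge1$. Then, for $0<\eta<\frac12$,
\[
\operatorname{Leb}\big\{x\in Q:|u(x)|<\eta^{CM}\big\}\le\eta.
\]
\end{lemma}

\begin{proof}
We use Cartan's estimate \cite[Lecture 11]{Le}. If $|u|\le1$ on a disc of radius $2\ex R$ and $|u|\ge\ex^{-M}$ at its centre, then $\ln|u|\ge-CM\ln(1/\eta)$ on the concentric disc of radius $R$, outside discs whose radii add up to at most $\eta R$.

Fix $R$ small in terms of $\Omega$. Start from a maximum point and apply the estimate repeatedly with $\eta=1/100$. After a bounded number of steps we obtain an $R$-dense finite subset of $Q$ on which $|u|\ge\ex^{-CM}$. Now apply the estimate at each of these points, with $\eta/C$ in place of $\eta$.
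\end{proof}

\end{document}
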